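\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{pf}{\medskip\noindent{\it Proof --- \ }}{\hfill\nobreak$\Box$\par\bigbreak}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sel}{\mathcal S}
\newcommand{\TT}{\mathbf T}
\newcommand{\tH}{\widetilde H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\diag}{\operatorname{diag}}
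\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sha}{\operatorname{Sha}}

\begin{document}

\title[Selmer ranks and critical Eisenstein points]{Selmer ranks and $p$-adic $L$-functions at critical Eisenstein points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a non-CM elliptic curve over $\Q$ and all but finitely many ordinary primes $p$, we prove that the corank of the $p^\infty$-Selmer group is the least order of vanishing, at the critical Eisenstein points of the eigencurves, of the Rankin--Selberg $p$-adic $L$-function of the curve. There is no restriction on the rank and no hypothesis on $p$-adic heights. At non-anomalous primes we compute the leading term up to a unit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Objectives and motivation}

Our purpose is to prove a $p$-adic form of the conjecture of Birch and Swinnerton-Dyer in every rank. Let $E/\Q$ be an elliptic curve, $p$ a good ordinary prime, and $r$ the corank of the $p^\infty$-Selmer group. One expects the cyclotomic $p$-adic $L$-function of $E$ to vanish to order $r$ at the centre (\cite{MTT}), and Kato (\cite{Ka}) proved that the order is at least $r$. The opposite inequality asks one to produce Selmer classes from a zero. Given the main conjecture (\cite{Ka}, \cite{SU}, \cite{BCS}), it is equivalent to the non-degeneracy of the cyclotomic height on the Selmer group (\cite{Sc}, \cite{PR}). This is known for CM curves of rank one (\cite{Bt}), but is open for other curves of rank one and for CM curves of rank two (see \cite{Ban}).

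This lower bound on Selmer groups is one of the two motivations that Bella\"iche gave for his work on critical $p$-adic $L$-functions (\cite[\S1.6]{Be}). The strategy he describes, developed with Chenevier in \cite{BC2}, uses a point of an eigenvariety where the Galois representation is reducible and contains the trivial character, and where the refinement is critical. The hope is that the $p$-adic $L$-function and the geometry near such a point account for any number of independent extensions.

We carry out a variant of that strategy. Our reducible point is a critical Eisenstein point $x$ of an eigencurve, and $E$ enters through a Rankin--Selberg convolution. This gives a function $L(y,s)$, with $y$ on the eigencurve, whose restriction to $y=x$ is a multiple of the cyclotomic $p$-adic $L$-function of $E$. Its derivatives in $y$ are analogues of the secondary $L$-functions of \cite{Be}. We show that their central values determine $r$.

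The closest earlier results in arbitrary rank are those of Kurihara (\cite{Ku}), Kim (\cite{Kim}) and W.~Zhang (\cite{Zh}). They recover $r$ from an infinite system of Kolyvagin derivatives modulo powers of $p$, indexed by products of auxiliary primes. We also use auxiliary primes, but only to choose the tame level. After that, $r$ is the order of a single analytic function in characteristic zero. Critical Eisenstein points were used by Loeffler and Rivero (\cite{LR}) for another purpose, the comparison of Euler systems.

\subsection{Notations and conventions}

We fix a prime $p\geq5$, embeddings of $\bar\Q$ in $\C$ and $\bar\Q_p$, and a $p$-ordinary newform $f$ of weight $k+2\geq 2$ for $\Gamma_0(N)$, with $p\nmid N$. Frobenius elements are arithmetic, $\eps$ is the cyclotomic character, $\langle\eps\rangle$ is its pro-$p$ part, and $\log=\log_p\circ\,\eps$. Coefficients lie in a finite extension $F$ of $\Q_p$, enlarged when needed, with integers $\OO$ and uniformizer $\varpi$.

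Let $V=\rho_f(-k/2)\simeq V^\vee(1)$. We fix a stable lattice $T$ over the integers $\OO_0$ of a field of definition, and write $\bar T$ for its reduction. At $p$ we have the ordinary filtration $0\to T^+\to T\to T^-\to0$. We put
$$r=\dim H^1_f(\Q,V).$$
Let $L_p(f,s)$ be the $p$-adic $L$-function of the ordinary refinement of $f$, {\bf normalized so that the centre is $s=0$}. The dual Selmer group of $V/T$ over the cyclotomic $\Z_p$-extension, localized and completed at $s=0$, has the form
$$\bigoplus_{i=1}^r F[[s]]/(s^{e_i}),\qquad e_i\geq1.$$
We make three hypotheses.
\begin{itemize}
\item[(H1)] In some basis of $T$, the image of $G_\Q$ contains $\SL_2(\Z_p)$.
\item[(H2)] $H^0(\Q_\ell,\bar T)=0$ for every $\ell\mid N$.
\item[(H3)] $\ord_{s=0}L_p(f,s)=e_1+\dots+e_r$.
\end{itemize}
The last one is the cyclotomic main conjecture at the single point $s=0$. {\bf For a non-CM elliptic curve, all three hold at all but finitely many ordinary primes}. Indeed (H1) follows from Serre's open image theorem, (H2) from the finiteness of $E(\Q_\ell)_{\rm tors}$, and (H3) from \cite[Theorem 1.1.2]{BCS}, which gives Mazur's main conjecture, integrally, under (H1).

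The group $\SL_2(\Z_p)$ is topologically perfect. So (H1) has the following consequence, which we use often:
\begin{equation}\label{perfect}
\begin{minipage}{0.85\textwidth}
every element of $\SL_2(\Z_p)$ is the image of an element of $G_\Q$ acting trivially on the maximal prosolvable extension of $\Q$.
\end{minipage}
\end{equation}

\subsection{Reminder about Eisenstein points and Rankin--Selberg $L$-functions}

Let $\psi$ be an odd primitive Dirichlet character of conductor $M$ prime to $Np$, and let $w\geq3$ be odd. The Eisenstein series of weight $w$ with eigenvalues $1+\psi(\ell)\ell^{w-1}$ has a refinement of slope $w-1$. This refinement defines a smooth point $x=x_{w,\psi}$ of the cuspidal eigencurve of tame level $M$ (\cite{BC1}, \cite[\S2]{Be}). In this paper a {\it critical Eisenstein point} means such a point; we do not assume that the weight map is \'etale there. We write $t$ for a local parameter at $x$ and put $\eta=\psi\eps^{w-1}$.

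Let $g_y$ be the eigenform at a point $y$ near $x$. Hida's construction (\cite{Hi}; see \cite{Lo} for non-ordinary $g_y$) multiplies the $p$-depletion of $g_y$ by a family of Eisenstein series and projects the product to the ordinary family through $f$. The result is analytic in that family, in $y$ and in a cyclotomic variable. It interpolates the critical values of $L(f'\times g_y,\cdot)$ when $f'$ has larger weight than $g_y$. We call $L(y,s)$ its restriction to $f'=f$, with the same normalization of $s$ as above. We shall see in Proposition~\ref{factor} that $L_p(f,s)$ divides $L(x,s)$, and we put
$$c_x=\lim_{s\to0}L(x,s)/L_p(f,s).$$

\subsection{Results}

\subsubsection{The order of vanishing}

\begin{itheorem}\label{main}
Assume {\rm(H1)--(H3)}.
\begin{itemize}
\item[(i)] At every critical Eisenstein point $x$ we have $\ord_{y=x}L(y,0)\geq r$.
\item[(ii)] There are infinitely many $\psi$, and for each an integer $a$, such that at $x=x_{w,\psi}$, for every $w>1$ with $w\equiv1\pmod{(p-1)p^a}$, we have $c_x\neq0$ and
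$$\ord_{y=x}L(y,0)=r.$$
\end{itemize}
\end{itheorem}

\begin{icorollary}
Let $E/\Q$ be an elliptic curve without complex multiplication. For all but finitely many ordinary primes $p$,
$$\operatorname{corank}\operatorname{Sel}_{p^\infty}(E/\Q)=\min_x\ \ord_{y=x}L(y,0),$$
where $x$ runs over the critical Eisenstein points.
\end{icorollary}

\subsubsection{The zeros of the two-variable function}

\begin{itheorem}\label{branches}
Let $x$ be as in Theorem~\ref{main}(ii). Near $(x,0)$, the divisor of $L(y,s)$ is the sum of $r$ distinct smooth branches, each with multiplicity one. Their intersection multiplicities with the line $y=x$ are $e_1,\dots,e_r$.
\end{itheorem}

So $L_p(f,s)$ is, up to a unit, the restriction to a line of a function of two variables whose multiplicity is exactly $r$. The expected equality $\ord_{s=0}L_p(f,s)=r$ says that this line is tangent to no branch.

\subsubsection{The leading term}

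In \S\ref{secondary} we attach to $x$ and $t$ a bilinear form $B_x$ on $H^1_f(\Q,V)$, the {\it secondary height}.

\begin{itheorem}\label{leading}
Let $x$ be as in Theorem~\ref{main}(ii). Then $B_x$ is non-degenerate. Suppose moreover that $f$ comes from an elliptic curve $E$ with $a_p\not\equiv1\pmod p$, and normalize $L_p(f,s)$ by the N\'eron period. Then, up to an element of $\Z_p^\times$,
$$\lim_{y\to x}\frac{L(y,0)}{t(y)^r}=c_x\cdot\#\big(\Sha(E/\Q)[p^\infty]/{\rm div}\big)\cdot\det B_x .$$
Here $\rm div$ is the maximal divisible subgroup, and the determinant is taken in a basis of $H^1_f(\Q,T_pE)$.
\end{itheorem}

\subsection{Method and plan of the paper}

In section 2 we represent a Selmer complex near $(x,0)$ by a square matrix $D(t,s)$. In the cases of interest its linear part is $tB_x-sh$, where $h$ is the cyclotomic height. The form $B_x$ is a Massey product built from the two extensions between $1$ and $\eta$. It is a relative of the derived heights of \cite{BD1} and of the generalized Bockstein maps of \cite{LLSWW}.

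Section 3 contains the main point: unlike $h$, the form $B_x$ can be moved. Multiplying $\psi$ by a character of $p$-power order leaves the Galois modules unchanged modulo $\varpi$, but changes the local conditions at the new ramified primes. This principle is due to Mazur and Rubin (\cite{MR2}), who use it to compare Selmer ranks. Here the Selmer group stays fixed, and each new prime adds a form of rank one to the reduction of the Massey product. Sen's theory then controls the remaining indeterminacy, which is a multiple of $h$.

In section 4 we show that $\det D$ divides $L(y,s)$, using the Beilinson--Flach classes of Loeffler and Zerbes (\cite{LZ}). By (H3) the quotient is a unit at the points constructed in section 3, and the theorems follow.

\subsection{Perspectives}

We prove neither the non-degeneracy of $h$ nor the finiteness of $\Sha$, and our characters $\psi$ depend on $f$ and $p$. It is natural to ask whether equality holds in Theorem~\ref{main} at every critical Eisenstein point. Section 3 uses $f$ only through its Galois representation. One may therefore hope to extend it to the unitary groups of \cite[\S1.6]{Be}, where the analytic input of section 4 would have to be supplied.

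\section{Selmer complexes and critical Eisenstein points}

\subsection{Selmer complexes}\label{selmer}

Let $\Sigma$ be a finite set of primes containing those dividing $Np$, and $G_\Sigma$ the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{\infty\}$. For a representation $U$ of $G_\Sigma$, put $X=T\otimes U$, $X^\pm=T^\pm\otimes U$, and
$$C(X)=\operatorname{Cone}\big(C^\bullet(G_\Sigma,X)\to C^\bullet(\Q_p,X^-)\big)[-1].$$
We define $C_c(X)$ in the same way, adding $\bigoplus_{\ell\in\Sigma,\,\ell\neq p}C^\bullet(\Q_\ell,X)$ to the target. Their cohomology groups are $\tH^i(X)$ and $\tH^i_c(X)$. We use the following facts (\cite{Ne}, and \cite{Po} for affinoid coefficients).

These complexes are perfect, exact in $U$, and compatible with base change. The complex $C(X)$ is dual to $C_c(T\otimes U^\vee)[3]$. Its Euler characteristic is zero by Tate's formulas. If $U$ is residually an extension of characters, then $C(X)$ has amplitude $[1,2]$, because $\bar T$ is irreducible. In particular, $\tH^1(X)$ is then free when $U$ is an $\OO$-lattice.

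We say that $X$ is {\it acyclic at} $\ell\neq p$ if $H^*(\Q_\ell,X)=0$. Adding such a prime to $\Sigma$ changes nothing. The representation $V$ is acyclic at every $\ell\neq p$, the space $\tH^1(V)$ is $H^1_f(\Q,V)$, and $\tH^2(V)$ is its dual. We identify maps $\tH^1(V)\to\tH^2(V)$ with bilinear forms on $\tH^1(V)$.

Near $s=0$, the complex $C(V\langle\eps\rangle^{-s})$ is represented by the matrix $\diag(s^{e_i})$. We fix such a representation. It provides bases of $\tH^1(V)$ and $\tH^2(V)$, in which we write bilinear forms as matrices. The derivative of $\diag(s^{e_i})$ at $0$ is $-h$, where $h$ is the connecting map of the extension with class $\log$. Up to sign, $h$ is the cyclotomic height.

\subsection{The secondary height}\label{secondary}

\begin{definition}
Let $\eta\neq1$ be a character of $G_\Sigma$. An {\it $\eta$-flag} is a representation
$$U=\begin{pmatrix}1&b&a\\0&\eta&c\\0&0&1\end{pmatrix}$$
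whose two-dimensional quotient $U_1$ and two-dimensional subrepresentation $U_2$ are both non-split. For $\gamma\in F$, we write $U(\gamma)$ for the flag obtained by replacing $a$ by $a+\gamma\log$.
\end{definition}

Suppose that $\tH^1(V\eta)=0$, so that $C(V\eta)$ is acyclic. Each $z\in\tH^1(V)$ then has a unique lift $\tilde z\in\tH^1(V\otimes U_1)$. We set
$$B_U(z,z')=\langle\partial\tilde z,z'\rangle,$$
where $\partial$ is the connecting map of $0\to V\to V\otimes U\to V\otimes U_1\to0$. Conjugating $U$ by a triangular matrix multiplies $B_U$ by a non-zero scalar. Since $\partial$ is additive in the extension class,
\begin{equation}\label{shift}
B_{U(\gamma)}=B_U+\gamma h.
\end{equation}

Now let $x=x_{w,\psi}$. By the theorem of Bella\"iche and Chenevier, the reducibility ideal of the Galois pseudocharacter at $x$ is the maximal ideal $(t)$ (\cite{BC1}; see \cite[\S2.1]{Be} for arbitrary tame level). So on a small disc around $x$, the pseudocharacter is the trace of a representation
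$$\rho=\begin{pmatrix}1+ta&tb\\c&d\end{pmatrix},\qquad d\equiv\eta\pmod t,$$
in which $b$ and $c$ define non-split extensions modulo $t$. If $v_1,v_2$ is the basis, then $U_x=\rho/(t^2v_1,tv_2)$ is an $\eta$-flag in the basis $tv_1,v_2,v_1$. Its two-dimensional quotient is $\rho_x=\rho/t$. We put $B_x=B_{U_x}$ when $\tH^1(V\eta)=0$.

\begin{lemma}\label{matrix}
Near $(x,0)$, the complex $C(V\otimes\rho\,\langle\eps\rangle^{-s})$ is represented, in degrees $1$ and $2$, by a square matrix $D(t,s)$ of size at least $r$ with $D(0,0)=0$. If $\tH^1(V\eta)=0$, the size is $r$ and we may arrange that
$$D(0,s)=\diag(s^{e_i}),\qquad\frac{\partial D}{\partial t}(0,0)=B_x.$$
\end{lemma}
\begin{pf}
Take a minimal free complex over the local ring. Its size is $\dim\tH^2(V\otimes\rho_x)$, and this space surjects onto $\tH^2(V)$.

If $\tH^1(V\eta)=0$, then $C(V\eta\langle\eps\rangle^{-s})$ is acyclic near $s=0$. The projection $\rho_x\to1$ therefore identifies the restriction of our complex to $t=0$ with the minimal complex of $V\langle\eps\rangle^{-s}$, and we lift the bases of the latter. The derivative in $t$ is the connecting map of $0\to\rho_x\to\rho/t^2\to\rho_x\to0$. The push-out of this extension along $\rho_x\to1$ is $U_x$.
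\end{pf}

\subsection{Generic forms}

For an $r\times r$ matrix $B$ and $I\subset\{1,\dots,r\}$, let $B_I$ be the principal minor, with $B_\emptyset=1$. Put $I_e=\{i:e_i>e\}$. For each $e$ occurring among the $e_i$, set
$$P_e(X)=\sum_{I_e\subset I\subset I_{e-1}}B_I\,X^{|I|-|I_e|}.$$
Let $\Phi(B)$ be the product, over these $e$, of the constant coefficient, the top coefficient and the discriminant of $P_e$. Diagonal matrices show that $\Phi$ is a non-zero polynomial. We call $B$ {\it generic} if $\Phi(B)\neq0$. This condition is invariant under scaling, and it implies $\det B\neq0$ and $B_{I_1}\neq0$.

\begin{lemma}\label{newton}
Let $D(t,s)$ be an analytic matrix with $D(0,s)=\diag(s^{e_i})$, such that $B=\partial_tD(0,0)$ is generic. Then, after enlarging $F$, $\det D$ is a unit times $\prod_{i=1}^r(t-\phi_i(s))$, where the $\phi_i$ are distinct convergent series of orders $e_i$.
\end{lemma}
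\begin{pf}
We have $\det D=\sum_I t^{|I|}(B_I+\cdots)\prod_{i\notin I}s^{e_i}$, where the dots vanish at the origin. Substitute $t=s^eX$. The lowest power of $s$ comes from the sets with $I_e\subset I\subset I_{e-1}$, and its coefficient is $X^{|I_e|}P_e(X)$. The roots of $P_e$ are simple and non-zero, so by Hensel's lemma each gives a branch $t=\phi(s)$ of order $e$. This makes $r$ distinct branches in all. They exhaust the divisor because $\det D(t,0)$ has order $r$.
\end{pf}

\section{Construction of Eisenstein points with non-degenerate height}

This section proves the following theorem.

\begin{theorem}\label{nondeg}
Assume {\rm(H1)} and {\rm(H2)}. There are infinitely many $\psi$ with the following property. For $a$ large and all $w>1$ with $w\equiv1\pmod{(p-1)p^a}$, at $x=x_{w,\psi}$ we have $\tH^1(V\eta)=0$, the form $B_x$ is non-degenerate, and $B_x+\gamma h$ is generic for some $\gamma$.
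\end{theorem}

We write $\Phi$ in the coordinates given by a basis of $\tH^1(T)$, and scale it so that it is integral with non-zero reduction $\bar\Phi$. Let $\delta\geq1$ bound its degree.

\subsection{The residual flag}

\subsubsection{The residual character}

Choose $n>p\delta^2$, prime to $p$ and divisible by the order of the multiplicative group of the residue field of $\OO_0$. By \eqref{perfect}, there are infinitely many primes $q\nmid Np$ with $q\equiv1\pmod n$ whose Frobenius acts on $\bar T$ by $-1$. Fix one. Let $\chi_0$ be a character modulo $q$ whose order is the prime-to-$p$ part of $q-1$; it is odd. Put $\chi=\chi_0\xi$, where $\xi$ has $q$-power order and $q$-power conductor.

We identify $\chi$ with its reduction and extend the scalars of $\bar T$ to $\F=\F_p(\chi)$. We have $\#\F>p\delta^2$. Since $p-1\geq4$ divides the order of $\chi$, the characters $\chi$ and $\chi^{-1}$ are not conjugate over $\F_p$.

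Call $\Sigma$ {\it allowed} if it consists of the primes dividing $Npq$ and of further primes at which $\bar T$ and $\chi^{\pm1}$ are acyclic.

\begin{lemma}\label{chi}
If the conductor of $\xi$ is large enough, the following hold.
\begin{itemize}
\item[(i)] The modules $\bar T$, $\chi^{\pm1}$ and $\bar T\chi^{\pm1}$ are acyclic at every $\ell\mid Nq$.
\item[(ii)] On $G_{\Q_p}$ we have $\chi^{\pm1}\neq1,\bar\eps$ and $\bar T^-\chi^{\pm1}\neq1$.
\item[(iii)] For allowed $\Sigma$, the space $H^1(G_\Sigma,\chi^{\pm1})$ is a line which injects in $H^1(\Q_p,\chi^{\pm1})$, and $H^2(G_\Sigma,\chi^{\pm1})=0$.
\end{itemize}
\end{lemma}
\begin{pf}
For $\bar T$, (i) follows from (H2), the choice of $q$ and local duality. For the other modules it holds at $q$ because $\chi$ is ramified there. At a prime $\ell\mid Np$, the remaining conditions in (i) and (ii) exclude finitely many values of $\chi(\ell)$, and the order of $\xi(\ell)$ tends to infinity with the conductor.

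A class in $H^1(G_\Sigma,\chi^{\pm1})$ which is trivial at $p$ is locally trivial everywhere. It therefore comes from the $\chi^{\pm1}$-part of the $p$-class group of the field cut out by $\chi$. By Washington's theorem (\cite{Wa}), the $p$-class groups stabilize in the cyclotomic $\Z_q$-extension of an abelian field, so this part is zero for $\xi$ of large conductor. Now $H^1(\Q_p,\chi^{\pm1})$ is a line by (ii), and the global groups satisfy $\dim H^1=1+\dim H^2$ because $\chi$ is odd. This gives (iii).
\end{pf}

We fix such a $\chi$.

\subsubsection{Integral flags}

\begin{lemma}\label{lattice}
There is a $\chi$-flag $\bar U$ over $\F$, unramified outside $pq$ and isomorphic to $1\oplus\chi\oplus1$ on the inertia group $I_q$, with the following property. Let $\Sigma$ be allowed, $\eta:G_\Sigma\to\OO^\times$ a lift of $\chi$, and $U$ an $\eta$-flag over $F$. Then $U$ is conjugate by a triangular matrix to $U^\circ(\gamma)$, for some $\gamma\in F$ and some flag $U^\circ$ over $\OO$ with reduction $\bar U$.
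\end{lemma}
\begin{pf}
By Lemma~\ref{chi}(iii), $H^1(G_\Sigma,\OO(\eta^{\pm1}))$ is free of rank one and surjects onto $H^1(G_\Sigma,\chi^{\pm1})$, which does not depend on $\Sigma$. After conjugation we may thus assume that $b$ and $c$ are integral and reduce to non-trivial cocycles $\bar b,\bar c$ fixed in advance. Then $a\bmod\OO$ is a homomorphism $G_\Sigma\to F/\OO$.

Let $\ell\in\Sigma$, $\ell\neq p$. As $\OO(\eta^{\pm1})$ is acyclic at $\ell$, an integral unipotent conjugation kills $b$ and $c$ on $G_{\Q_\ell}$. This changes $a$ by an integral function and turns it into a homomorphism $G_{\Q_\ell}\to F$, which must be unramified. So $a\bmod\OO$ is unramified outside $p$. By class field theory it lifts to a multiple of $\log$, and after subtracting this multiple $a$ is integral.

The same local splitting shows that, at each $\ell\neq p$, the reduced flag is the sum of $\chi$ and an unramified representation. The splitting of the reduction depends only on $\bar b$ and $\bar c$. Hence the entries $\bar a$ of two such reductions differ by a homomorphism unramified outside $p$, which another multiple of $\log$ removes. We may therefore take for $\bar U$ the reduction obtained from any one flag, for instance the flag of the point $x_{p,\chi}$, which is defined over $\Q_p(\chi)$.
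\end{pf}

Put
$$Y=\bar T\chi,\qquad Y'=\bar T\chi^{-1},\qquad Z=\bar T\otimes\bar U_1,\qquad Z'=\bar T\otimes\bar U_2^\vee.$$
Then $Z$ and $Z'$ are extensions of $\bar T$ by $Y$ and $Y'$. They are non-split, as one sees by taking the trace on $\operatorname{End}\bar T$. By Lemma~\ref{chi}, $Z^-$ and $Z'^-$ are non-split extensions whose subcharacters are non-trivial, so they have no $G_{\Q_p}$-invariants. Therefore
$$\tH^1(Y)\subset\tH^1(Z)\subset H^1(G_\Sigma,Z),$$
and likewise for $Y'$ and $Z'$.

\subsection{Auxiliary primes}

Let $\zeta$ be a root of unity of order $p^m$, with $m$ so large that $\zeta-1$ has smaller valuation than a uniformizer $\varpi_0$ of $\OO_0$. Let $K$ be the field cut out by $\bar T$, $\bar U$ and $\mu_{p^m}$. By \eqref{perfect}, $\Gal(K/\Q)$ contains a copy of $\SL_2(\F_p)$ acting trivially on $\bar U$ and $\mu_{p^m}$.

Fix $\lambda\in\F_p^\times\setminus\{\pm1\}$ and $\iota\in I_q$ with $\chi(\iota)=\lambda^{-1}$. We call a prime $\ell\nmid Npq$ {\it active} if its Frobenius in $\Gal(K/\Q)$ is $\tau=\diag(\lambda,\lambda^{-1})\iota$, and {\it silent} if it is $(-1)\iota$. In both cases $\ell\equiv1\pmod{p^m}$, and $\bar T$ and $\chi^{\pm1}$ are acyclic at $\ell$. At a silent prime, $Y$ and $Y'$ are acyclic too.

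The element $\tau$ has order prime to $p$, and $Y^\tau=Z^\tau$ and $Y'^\tau=Z'^\tau$ are lines. We fix an isomorphism $\mu_p\simeq\F_p$ and dual bases of these two lines. For active $\ell$ and $X\in\{Y,Y',Z,Z'\}$ this gives
$$H^1(\Q_\ell,X)=\Hom(G_{\Q_\ell},\F_p)\otimes\F.$$
The Tate pairing becomes the alternating Hilbert pairing on the plane $\Hom(G_{\Q_\ell},\F_p)$. We write $u$ for the unramified homomorphism with $u(\Frob_\ell)=1$.

\begin{lemma}\label{cheb}
Let $\varphi$ and $\varphi'$ be linear forms on $H^1(G_\Sigma,Z)$ and $H^1(G_\Sigma,Z')$. There is an active prime $\ell\notin\Sigma$ such that $\loc_\ell z=\varphi(z)u$ and $\loc_\ell z'=\varphi'(z')u$ for all $z,z'$.
\end{lemma}
\begin{pf}
Restricting bases of the two spaces to $G_K$ gives a homomorphism $G_K\to Z^i\oplus Z'^j$. Its image $J$ is an $\F_p[G_\Q]$-module. The isotypic components of the target under $\F_p[I_q]$ are $Y^i$, $Y'^j$ and the invariants. So $J$ is the sum of its intersections with these. The first two intersections are $\F$-subspaces, since $\chi(I_q)$ spans $\F$.

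Suppose that $J\not\supset Y^i$. As $Y$ is absolutely irreducible, some class $z\neq0$ then has $z(G_K)\subset Z^{I_q}$. The span of $z(G_K)$ is a submodule of $Z$ meeting $Y$ trivially, so it is zero because $Z$ is non-split. But restriction to $G_K$ is injective, since a central element of $\Gal(K/\Q)$ acts on $Z$ by $-1$. This is a contradiction. Hence $J\supset Y^i$, and similarly $J\supset Y'^j$.

For $g\in G_K$ we have $z(g\tau)=z(g)+z(\tau)$. So the values of the basis classes at $g\tau$, taken in the $\tau$-coinvariants, can be prescribed freely. We conclude by Chebotarev's theorem.
\end{pf}

\subsection{Moving the residual height}

\subsubsection{Rigid data}

A {\it datum} $\LL$ is a finite set $S$ of active primes together with a ramified line $\LL_\ell\subset\Hom(G_{\Q_\ell},\F_p)$ for each $\ell\in S$. We then take $\Sigma=S\cup\{\ell\mid Npq\}$. For $X\in\{Y,Y',Z,Z'\}$, let $H_\LL(X)\subset\tH^1(X)$ consist of the classes lying in $\LL_\ell\otimes\F$ at every $\ell\in S$. Each $\LL_\ell$ is its own orthogonal, so global duality gives an exact sequence
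\begin{multline}\label{PT}
0\to H_\LL(Y)\to\tH^1(Y)\to\bigoplus_{\ell\in S}H^1(\Q_\ell,Y)/(\LL_\ell\otimes\F)\\
\to H_\LL(Y')^\vee\to\tH^2(Y)\to\bigoplus_{\ell\in S}H^2(\Q_\ell,Y)\to0,
\end{multline}
and another with $Y$ and $Y'$ exchanged. Counting dimensions gives $\dim H_\LL(Y)=\dim H_\LL(Y')$. We call $\LL$ {\it rigid} if this dimension is zero.

\begin{lemma}\label{rigid}
There is a rigid datum.
\end{lemma}
\begin{pf}
This is the usual argument of \cite{MR1}. If $\LL$ is not rigid, choose by Lemma~\ref{cheb} an active $\ell$ at which both $H_\LL(Y)$ and $H_\LL(Y')$ have non-zero localization. By reciprocity, a class for $Y$ which satisfies the conditions at $S$, with no condition at $\ell$, is orthogonal to $u$, hence unramified at $\ell$. So adding $\ell$, with any ramified line, replaces $H_\LL(Y)$ by the kernel of $\loc_\ell$.
\end{pf}

Let $\LL$ be rigid, and put $H=\tH^1(T)\otimes\F\subset\tH^1(\bar T)$. The obstruction to lifting $z\in H$ to $\tH^1(Z)$ lies in $\tH^2(Y)$. It is locally trivial at $S$, where $\bar T$ is acyclic, so it vanishes by \eqref{PT}. Again by \eqref{PT}, $z$ has a unique lift $\tilde z\in H_\LL(Z)$. In the same way $z'\in H$ has a unique lift $\tilde z'\in H_\LL(Z')$. We define a form on $H$ by
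$$B_\LL(z,z')=\langle\partial\tilde z,z'\rangle,$$
where $\partial:\tH^1(Z)\to\tH^2(\bar T)$ is the connecting map of $\bar T\otimes\bar U$.

\subsubsection{The effect of one prime}

\begin{lemma}\label{boundary}
For $\beta\in\tH^1(Y)$ and $z'\in H$, we have
$$\langle\partial\beta,z'\rangle=\pm\sum_{\ell\in\Sigma,\ \ell\neq p}\langle\loc_\ell\beta,\loc_\ell\tilde z'\rangle .$$
This remains true when active primes are added to $\Sigma$.
\end{lemma}
\begin{pf}
On $\tH^1(Y)$, the map $\partial$ is the connecting map of $\bar T\otimes\bar U_2$. Up to sign it is adjoint to the connecting map $\partial':\tH^1_c(\bar T)\to\tH^2_c(Y')$ of $Z'$. Since $\bar T$ is acyclic at the primes $\ell\neq p$ of $\Sigma$, we have a triangle
$$C_c(Y')\to C(Z')\to C_c(\bar T)\oplus\bigoplus_{\ell\neq p}C^\bullet(\Q_\ell,Y').$$
Applied to $\tilde z'$, it shows that $\pm\partial'z'$ is the image of $(\loc_\ell\tilde z')_\ell$ under the boundary map to $\tH^2_c(Y')$. That boundary map is adjoint to localization.
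\end{pf}

\begin{lemma}\label{update}
Let $\LL$ be rigid and let $\varphi,\varphi'$ be linear forms on $H$. There is $d\in\F$ such that, for every $j\in\F_p\setminus\{d\}$, some rigid datum $\LL_j$ satisfies
$$B_{\LL_j}=B_\LL\pm\frac{\varphi\otimes\varphi'}{j-d},$$
with a sign independent of $j$.
\end{lemma}
\begin{pf}
By Lemma~\ref{cheb}, choose an active $\ell\notin S$ with $\loc_\ell\tilde z=\varphi(z)u$ and $\loc_\ell\tilde z'=\varphi'(z')u$ for all $z,z'\in H$. Take $v\in\Hom(G_{\Q_\ell},\F_p)$ with $\langle v,u\rangle=1$.

Consider the classes for $Y$ satisfying the conditions at $S$, with no condition at $\ell$. By rigidity and global duality, they map isomorphically onto $H^1(\Q_\ell,Y)/\F u$. So they form a line, with a generator $\beta$ such that $\loc_\ell\beta=v+du$ for some $d\in\F$.

Let $\LL_j$ be obtained by adding $\ell$ with the line spanned by $v+ju$. It is rigid for $j\neq d$. The lift of $z$ to $H_{\LL_j}(Z)$ is
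$$\tilde z+\frac{\varphi(z)}{j-d}\,\beta.$$
In Lemma~\ref{boundary} the terms at $S$ vanish, so $\langle\partial\beta,z'\rangle=\pm\langle v+du,\varphi'(z')u\rangle=\pm\varphi'(z')$.
\end{pf}

We have no control on $d$, because it depends on a class ramified at $\ell$ itself. The size of $\F$ makes up for this.

\begin{prop}\label{steer}
There is a rigid datum with $\bar\Phi(B_\LL)\neq0$.
\end{prop}
\begin{pf}
Start from Lemma~\ref{rigid}, and let $(\varphi_i)$ be a basis of $H^\vee$. We add multiples of the $r^2$ forms $\varphi_i\otimes\varphi_{i'}$ one after another, in such a way that $\bar\Phi$ remains a non-zero polynomial in the coefficients not yet chosen. At each step the coefficient must avoid a set $A\subset\F$ of at most $\delta$ elements.

As $\#\F>p\delta^2$, there is $\mu\in\F^\times$ such that $\mu^{-1}\F_p^\times$ contains no difference of inverses of two non-zero elements of $A$. Apply Lemma~\ref{update} to $\mu\varphi_i$ and $\varphi_{i'}$. Two values of $j$ give coefficients $\pm\mu/(j-d)$ whose inverses differ by an element of $\mu^{-1}\F_p^\times$. So one of the two lies outside $A$.
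\end{pf}

We fix such a datum $\LL$.

\subsection{Return to characteristic zero}

\subsubsection{The character $\psi$}

There is a homomorphism $\nu:G_\Q\to\Z/p^m$, ramified only at $S$ and at silent primes, whose reduction modulo $p$ spans $\LL_\ell$ at each $\ell\in S$. To construct it, start from a sum of surjective homomorphisms of conductors $\ell\in S$. The field $K$ is unramified at $S$. So by Kummer theory and Chebotarev's theorem, for each $\ell\in S$ there is a silent prime $\ell'$ modulo which $\ell$ is not a $p$-th power while the other primes of $S$ are. Adding a homomorphism of conductor $\ell'$ then corrects the line at $\ell$ without affecting the other lines.

We put
$$\psi=\chi\cdot\zeta^\nu,$$
and add the silent primes used to $\Sigma$. This changes none of the residual complexes.

\begin{prop}\label{lift}
Let $\eta=\psi\eps^{w-1}$ with $w\equiv1\pmod{p-1}$, and let $U$ be an $\eta$-flag over $\OO$ with reduction $\bar U$. Then $\tH^1(V\eta)=0$, and $B_U$ is integral on $\tH^1(T)$ with reduction $B_\LL$. In particular $B_U$ is generic.
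\end{prop}
\begin{pf}
Let $\ell\in S$. On $G_{\Q_\ell}$, the lattice $T\eta$ is the sum of an acyclic character and a character $\theta=\theta_0\zeta^\nu$, where $\theta_0$ is unramified and $\theta_0\equiv1\pmod{\varpi_0}$. The group $H^1(\Q_\ell,\OO(\theta))$ is generated by the cocycle $(\theta-1)/(\zeta-1)$. By the choice of $m$, this cocycle reduces to $\nu\bmod p$. Thus every class in $H^1(\Q_\ell,T\eta)=H^1(\Q_\ell,T\otimes U_1)$ reduces into $\LL_\ell$.

We therefore have injections, after extending scalars from $\F$ to $\OO/\varpi$,
$$\tH^1(T\eta)/\varpi\hookrightarrow H_\LL(Y)=0,\qquad
\tH^1(T\otimes U_1)/\varpi\hookrightarrow H_\LL(Z)\hookrightarrow\tH^1(\bar T).$$
The first gives $\tH^1(V\eta)=0$. Then $\tH^1(T\otimes U_1)\to\tH^1(T)$ is a map of free modules of the same rank. It is injective modulo $\varpi$, hence an isomorphism. So the lift of a class of $\tH^1(T)$ is integral, and it reduces to the lift used to define $B_\LL$. Connecting maps and duality commute with reduction.
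\end{pf}

\subsubsection{Proof of Theorem~\ref{nondeg}}

Let $w\equiv1\pmod{p-1}$ and $x=x_{w,\psi}$. By Lemma~\ref{lattice}, $U_x$ is conjugate to $U_w(\gamma_w)$, where $U_w$ is a flag over $\OO=\OO_0[\psi]$ with reduction $\bar U$. By \eqref{shift}, $B_x$ is a non-zero multiple of $B_{U_w}+\gamma_wh$. Proposition~\ref{lift} gives all the assertions except the non-degeneracy of $B_x$.

The forms $B=B_{U_w}$ stay in a compact set of generic forms. The top coefficient of the polynomial $\gamma\mapsto\det(B+\gamma h)$ is $\pm B_{I_1}$, so its roots are bounded independently of $w$. It is thus enough to show that $|\gamma_w|\to\infty$ as $w\to1$ $p$-adically.

The Sen operator of $\rho$ has eigenvalues $0$ and a function with value $w-1\neq0$ at $x$. It is therefore zero on a direct summand of rank one, and the Sen operator of $U_x$ has rank one. Let $\Theta$ be the Sen operator of $U_w$. It is a triangular matrix over $\C_p$ with diagonal $(0,w-1,0)$. Passing to $U_w(\gamma_w)$ adds $\gamma_w$ to its upper right entry, so the condition on the rank reads
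\begin{equation}\label{pole}
\gamma_w=\frac{\Theta_{12}\Theta_{23}}{w-1}-\Theta_{13}.
\end{equation}

Any sequence of weights tending to $1$ has a subsequence along which $U_w$ converges uniformly to a $\psi$-flag $U_\infty$ with reduction $\bar U$. The Sen operators converge as well (\cite{Sen2}). By Lemma~\ref{chi}, $\psi$ is unramified and non-trivial on $G_{\Q_p}$, and both two-dimensional extensions in $U_\infty$ are non-split there. So inertia has infinite image on each of them. By Sen's theorem (\cite{Sen1}) their Sen operators are non-zero, which means that $\Theta_{12}\Theta_{23}$ has a non-zero limit. Hence $|\gamma_w|\to\infty$ by \eqref{pole}.

Finally, $q$ may be taken arbitrarily large, so there are infinitely many $\psi$. \hfill$\Box$

\section{$p$-adic $L$-functions}

\subsection{Restriction to the Eisenstein point}

The following factorization is standard (compare \cite{BD2}). We recall the argument because $w$ lies outside the range of interpolation for $f$. We view $L_p(f\otimes\psi,\cdot)$ as a function of a character of $\Z_p^\times$, with the trivial character as centre.

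\begin{prop}\label{factor}
Up to a nowhere vanishing analytic factor,
$$L(x_{w,\psi},s)=L_p(f,s)\,L_p(f\otimes\psi,\,z^{1-w}\langle z\rangle^s).$$
For fixed $\psi$, we have $c_x\neq0$ for all but finitely many $w$.
\end{prop}
\begin{pf}
The $p$-depleted Eisenstein series vary analytically with the weight. So Hida's construction gives a function $A(f',\sigma)$, where $f'$ runs over the ordinary family near $f$ and $\sigma$ stands for the pair formed by the Eisenstein weight and the cyclotomic variable. Let $A'(f',\sigma)$ be the corresponding product of two Mazur--Kitagawa functions (\cite{Kit}).

For $f'$ of large weight and $\sigma$ critical, the complex Rankin--Selberg $L$-function is the product of the $L$-functions of $f'$ and $f'\otimes\psi$, the second shifted by $w-1$. The Euler and Gamma factors in the interpolation formulas match. As $\eta$ is odd, the two periods of $f'$ each occur once. So, after absorbing signs and powers of the level in $A'$, the ratio $A/A'$ at these points depends only on $f'$. By density,
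$$A(f',\sigma_1)A'(f',\sigma_2)=A(f',\sigma_2)A'(f',\sigma_1)$$
identically. Thus $A(f,\cdot)$ and $A'(f,\cdot)$ are proportional.

Neither is zero. Indeed, in Eisenstein weight one both interpolate non-zero multiples of the products of central values of $f$ and $f\otimes\psi$ twisted by characters of $p$-power conductor, and almost all of these are non-zero (\cite{Ro}). The same theorem shows that $L_p(f\otimes\psi,\cdot)$ is a non-zero Iwasawa function on each component, which gives the last assertion.
\end{pf}

\subsection{A divisibility near the Eisenstein point}

\begin{theorem}\label{divides}
Assume {\rm(H1)}. At every critical Eisenstein point $x$, the function $\det D$ divides $L(y,s)$ in the local ring at $(x,0)$.
\end{theorem}

The proof is Kolyvagin's argument, with error terms because $\rho_y$ is residually reducible. As in \cite[\S5.3]{MR1}, the errors disappear when one approaches a given point.

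Let $\Sigma$ be the set of primes dividing $NMp$. The points $y$ of large integral weight accumulate at $x$. They are refinements of slope $w-1$ of cuspidal newforms of level $M$ and character $\psi$. We fix such a $y$, and $s_1\in F$, with $(y,s_1)$ close to $(x,0)$. Put $W_s=V\otimes\rho_y\langle\eps\rangle^{-s}$, and let $\TT_s\subset W_s$ be the lattice given by $T$ and a fixed lattice in $\rho_y$.

The groups $H^0$ and $H^2$ vanish for $W_{s_1}$ at each $\ell\neq p$ in $\Sigma$, and for $W^\pm_{s_1}$ at $p$. Indeed this condition is open, and it holds at $(x,0)$ because $w\geq3$ and the unit root of $f$ is not a root of unity.

\subsubsection{Beilinson--Flach classes}

\begin{prop}[Loeffler--Zerbes]\label{BF}
Let $\Delta$ be a small closed disc around $s_1$, and $W_\Delta$ the family of the $W_s$ over it. There are classes $c_n\in H^1(\Q(\mu_n),W_\Delta)$, for $n$ square-free and prime to a fixed integer, and a direct summand $\mathcal P$ of rank one in the free module $H^1(\Q_p,W_\Delta^-)$, with the following properties.
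\begin{itemize}
\item[(i)] For $s\in\Delta(F)$, the classes $c_n(s)$ lie in $H^1(\Q(\mu_n),\TT_s)$, are unramified outside $p$ as classes for $W_s$, and satisfy the Euler system norm relations.
\item[(ii)] If $p$ splits completely in a subfield of $\Q(\mu_n)$, the corestriction of $c_n$ to that subfield maps into $\mathcal P$ at every place above $p$.
\item[(iii)] Some $\OO(\Delta)$-linear form on $\mathcal P$ sends the image of $c_1$ to $L(y,\cdot)$.
\end{itemize}
\end{prop}
\begin{pf}
We specialize at $(f,g_y)$ the classes of \cite[Theorem A]{LZ}, with their norm relations normalized as in \cite[\S8.1]{LZ}. They are unramified outside $p$ by \cite[Prop.~2.4.4]{LZ}. Their denominators are bounded independently of $n$ and $s$ by \cite[Prop.~2.4.7]{LZ}, since $\TT_s/\varpi$ has no invariants over $\Q^{\rm ab}$. Rescaling gives (i).

The refinement of $g_y$ defines a rank one submodule of the $(\varphi,\Gamma)$-module of $W_\Delta^-$, and $\mathcal P$ is its $H^1$. The submodule and its quotient have no $H^0$ or $H^2$. Otherwise the product of the unit root of $f$ with a Hecke root of $g_y$ would be a power of $p$, which for large weight is excluded by comparing its valuation with its complex absolute value. So $\mathcal P$ is a direct summand of rank one. Assertion (ii) is the local property proved in \cite[\S7.1]{LZ}.

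Assertion (iii) is the explicit reciprocity law \cite[Theorem B]{LZ}, the linear form being Perrin-Riou's logarithm. The smoothing factor in that law is a unit if the auxiliary integer $c$ satisfies $c\equiv1\pmod p$ and $\psi(c)=-1$.
\end{pf}

\subsubsection{A uniform bound}

Let $v$ be the valuation with $v(\varpi)=1$.

\begin{prop}\label{bound}
For $s\in F$ close to $s_1$ such that $\tH^2(\TT_s)$ is finite and $L(y,s)\neq0$,
$$\len\tH^2(\TT_s)\leq v(L(y,s))+O(1),$$
where $O(1)$ is bounded independently of $s$.
\end{prop}
\begin{pf}
Write $\TT=\TT_s$, $A=\Hom(\TT,\mu_{p^\infty})$ and $\Sel=\tH^2(\TT)^\vee=\tH^1_c(A)$. The letter $C$ denotes a sufficiently large constant independent of $s$, and $|z|$ is the length of $\OO z$. The number $g$ of generators of $\Sel$ depends only on $\TT/\varpi$. By the local vanishing noted above, $\varpi^C$ kills $H^0(\Q_p,W_s^-/\TT^-)$ and the kernel of $\Sel\to H^1(G_\Sigma,A)$.

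{\it Step 1: the prime $p$.} Let $P\subset H^1(\Q_p,\TT^-)$ be the inverse image of the line $\mathcal P_s$. By continuity, the value at $s$ of a generator of $\mathcal P$ spans $P/{\rm tors}$ up to a bounded power of $\varpi$. So by (iii) the image of $\OO c_1(s)$ has colength at most $v(L(y,s))+C$ in $P$.

Write $c_1(s)=\varpi^{d_0}c'$ with $c'$ primitive in the free module $H^1(G_\Sigma,\TT)$. Let $\Sel_0\subset\Sel$ be the annihilator of the image of $P$ in $\tH^2(\TT)$. The localization of $c'$ lies in $P$ and maps to zero in $\tH^2(\TT)$. Hence
\begin{equation}\label{step0}
\len(\Sel/\Sel_0)\leq v(L(y,s))-d_0+C.
\end{equation}

{\it Step 2: derivative classes.} The image of $\rho_y$ is prosolvable. So by \eqref{perfect} some element acts on $\TT$ by $-1$ and trivially on all solvable extensions. Inertia at the primes dividing $M$ acts on $\rho_y$ by $1\oplus\psi$, so a product of such inertia elements acts by $\diag(1,-1)$. Multiplying it by an element given by \eqref{perfect}, we obtain $\sigma$ acting on $\TT$ by
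$$\begin{pmatrix}1&1\\0&1\end{pmatrix}\otimes\diag(1,-1)$$
and fixing $\Q(\mu_{p^\infty},p^{1/p^\infty})$. The $\sigma$-coinvariants of $\TT$ and of its dual are free of rank one.

Let $Q$ be a large power of $p$. We use primes $\ell$ with Frobenius $\sigma$ in $\Omega=\Q(\TT/Q^2,\mu_{Q^2},p^{1/Q})$. For products $n$ of such primes there are derivative classes $\kappa_n\in H^1(\Q,\TT/Q)$, unramified outside $\Sigma$ and $n$, with $\kappa_1=c_1(s)\bmod Q$. The singular part of $\kappa_{n\ell}$ at $\ell$ has the same order as $\loc_\ell\kappa_n$. This is \cite[Theorems 4.5.1 and 4.5.4]{Ru}, in the form of \cite[\S9.1]{Ru} that needs no $\Z_p$-extension. That form applies by (i) and the existence of the element $-1$.

The class $\kappa_n$ can be computed in the compositum of the subfields of degree $Q$ of the $\Q(\mu_\ell)$, $\ell\mid n$. The prime $p$ splits completely there. So by (ii), the image of $\kappa_n$ in $H^1(\Q_p,\TT^-/Q)$ comes from some $\pi\in P$.

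Put $d=v(Q)-|\kappa_n|$. As $H^0(\Q,\TT/\varpi)=0$, the class $\kappa_n$ is the image under $\varpi^d$ of a unique $\kappa_n'\in H^1(\Q,\TT/\varpi^{-d}Q)$. Then $\pi$ vanishes modulo $\varpi^d$, so $\pi\in\varpi^dP$ because $P$ is saturated. The kernel of $\varpi^d$ on the local cohomology groups involved is killed by $\varpi^C$. Hence the localization of $\varpi^C\kappa'_n$ at $p$ comes from $P$.

{\it Step 3: choice of primes.} Given $z\in\Sel$ and $\kappa\in H^1(\Q,\TT/Q)$, there are infinitely many $\ell$ as above with
\begin{equation}\label{choice}
|\loc_\ell z|\geq|z|-C,\qquad|\loc_\ell\kappa|\geq|\kappa|-C.
\end{equation}
Indeed, restriction to $G_\Omega$ is injective, again because of $-1$. The representation $W_s$ is absolutely irreducible, so the image of $\OO[G_\Q]$ contains $\varpi^C\operatorname{End}\TT$. The span of $\kappa(G_\Omega)$ therefore has image of length at least $|\kappa|-C$ in the $\sigma$-coinvariants, and the same holds for $z$. So each inequality fails for $\Frob_\ell=\sigma'\sigma$, with $\sigma'\in G_\Omega$, at most on one coset of a proper subgroup. These subgroups have index at least $p$, so two such cosets do not cover $G_\Omega$.

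{\it Step 4: induction.} Put $n_0=1$. For $i=1,\dots,g$, take $z_i\in\Sel_{i-1}$ of maximal order and choose $\ell_i$ satisfying \eqref{choice} for $z_i$ and $\kappa_{n_{i-1}}$. Set
$$n_i=n_{i-1}\ell_i,\qquad\Sel_i=\ker(\loc_{\ell_i}|\Sel_{i-1}),\qquad d_i=v(Q)-|\kappa_{n_i}|.$$
Then $d_i\leq d_{i-1}+C$, so we may choose $Q$ at the outset such that every $\varpi^{-d_i}Q$ kills $\Sel$. The singular part of $\kappa'_{n_i}$ at $\ell_i$ generates a submodule of colength at most $d_{i-1}-d_i+C$. In the reciprocity law for $\varpi^C\kappa'_{n_i}$ and an element of $\Sel_{i-1}$, only the term at $\ell_i$ can be non-zero. Therefore
\begin{equation}\label{stepi}
\len(\Sel_{i-1}/\Sel_i)\leq d_{i-1}-d_i+2C.
\end{equation}

Write $\Sel_{i-1}=\OO z_i\oplus\Sel'$. The projection $\Sel_i\to\Sel'$ has kernel killed by $\varpi^C$, so $\varpi^{iC}\Sel_i$ is a subquotient of $\varpi^{(i-1)C}\Sel'$. By induction, $\varpi^{iC}\Sel_i$ is generated by $g-i$ elements. Thus $\len\Sel_g\leq g^2C$. Adding \eqref{step0} and the inequalities \eqref{stepi} gives the result.
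\end{pf}

\subsubsection{Proof of Theorem~\ref{divides}}

The cyclotomic Selmer groups of $f$ and $f\otimes\psi$ are cotorsion (\cite[Theorem 17.4]{Ka}), so $\det D(0,s)\neq0$. On a small bidisc, $\det D$ is thus a unit times a monic polynomial in $s$.

Fix $(y,s_1)$ as above. The Selmer complex of $\TT_0$ over the Iwasawa algebra is represented by a square matrix. Its determinant $G(s)$ agrees with $\det D(t(y),s)$ up to a unit near $s_1$, and $\len\tH^2(\TT_s)=v(G(s))$ when $G(s)\neq0$. Letting $s\to s_1$ in Proposition~\ref{bound}, we get
$$\ord_{s=s_1}\det D(t(y),s)\leq\ord_{s=s_1}L(y,s).$$
This holds for every $s_1$ in the disc, over any finite extension of $F$. So the remainder in the Weierstrass division of $L$ by $\det D$ vanishes for a set of $y$ accumulating at $x$. Hence it is zero. \hfill$\Box$

\subsection{Proofs of the results of the introduction}

\subsubsection{Proof of Theorem~\ref{main}}

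By Lemma~\ref{matrix}, $t^r$ divides $\det D(t,0)$. With Theorem~\ref{divides} this proves (i).

For (ii), take $x$ as in Theorem~\ref{nondeg}, with $a$ large enough that $c_x\neq0$ (Proposition~\ref{factor}). Write
\begin{equation}\label{unit}
L(y,s)=R(t,s)\det D(t,s).
\end{equation}
On the line $t=0$, the determinant has order $\sum e_i$ at $s=0$. By (H3), so does $L(x,s)$. Hence $R$ is a unit. Finally $\det D(t,0)=t^r\det B_x+O(t^{r+1})$, and $\det B_x\neq0$. \hfill$\Box$

\subsubsection{Proof of Theorem~\ref{branches}}

Choose $\gamma$ such that $B_x+\gamma h$ is generic, and put $s'=s+\gamma t$. In the coordinates $(t,s')$, the matrix $D$ restricts to $\diag(s'^{e_i})$ on $t=0$, and its linear part is $t(B_x+\gamma h)-s'h$. We conclude by Lemma~\ref{newton} and \eqref{unit}. \hfill$\Box$

\subsubsection{Proof of Theorem~\ref{leading}}

The first assertion is part of Theorem~\ref{nondeg}. For the second, take $T=T_pE$. By (H2) and the condition on $a_p$, the group $\tH^2(T)$ is the dual of the classical $p^\infty$-Selmer group, and likewise over the cyclotomic $\Z_p$-extension. In particular the torsion of $\tH^2(T)$ is dual to $\Sha(E/\Q)[p^\infty]/{\rm div}$.

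Represent the Selmer complex of $T$ over the Iwasawa algebra by a square matrix whose value at $s=0$ is block diagonal, equal to $0\oplus D_0$ with $\det D_0\neq0$. Up to a unit, $\det D_0$ is the order of this torsion group. Let $D_1(s)$ be the $r\times r$ Schur complement of the second block. By the integral main conjecture,
$$\lim_{s\to0}L_p(f,s)/\det D_1(s)\in\Z_p^\times\cdot\det D_0.$$

The matrix $D_1(s)$ represents $C(V\langle\eps\rangle^{-s})$ near $s=0$. The bases it induces at $s=0$ are bases of $\tH^1(T)=H^1_f(\Q,T)$ and of the dual lattice $\tH^2(T)/{\rm tors}$. In the proof of Lemma~\ref{matrix} we may use $D_1(s)$ in place of $\diag(s^{e_i})$. Then \eqref{unit} gives $R(0,0)\in\Z_p^\times c_x\det D_0$, while the leading coefficient of $L(y,0)$ is $R(0,0)\det B_x$. \hfill$\Box$

\end{document}
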